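# Edge universality for products of many random matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the joint limit law of the largest singular values of a product of $M$ independent $N\times N$ matrices with i.i.d. real or complex entries. The limit is Tracy–Widom when $M=o(N)$, a universal critical process when $M\asymp N$, and Gaussian when $N\ll M\ll N^3$. At $M=N^3$ the centring stops being universal. This answers, at the soft edge, a question of Liu, Wang and Wang and a conjecture of Ahn.

## 1. Introduction

Let $\xi$ have $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. It is either real ($\beta=1$) or complex with $\mathbb E\xi^2=0$ ($\beta=2$). Let $X_1,X_2,\dots$ be independent $N\times N$ matrices whose entries are independent copies of $\xi/\sqrt N$. Put $Y_M=X_M\cdots X_1$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $Y_M^*Y_M$. For $A\succeq0$, let $\operatorname{spec}A\in\ell^2$ be its decreasing list of eigenvalues, padded with zeros.

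### Previous results

For **complex Gaussian** entries, Liu, Wang and Wang [LWW, Theorems 1.1–1.3] proved a transition from Tracy–Widom to Gaussian fluctuations of $\log\lambda_1$, through a law $F_{\rm crit}$ at $M\asymp N$; see also [ABK]. Their Question 4 asks for these theorems with general i.i.d. entries. They call it "one of the most challenging and difficult problems" on such products.

Ahn proved the critical limit for truncated unitary factors [A1], and then for a broad class of right unitarily invariant factors [A2]. For truncated orthogonal factors he obtained tightness. In [A2] he conjectured the same limit for complex i.i.d. entries, and a real analogue. The complex limit dynamics is studied further in [AM].

For non-Gaussian entries and growing $M$, the known results concern the norm of a single propagated vector [HN] and the global law [HJ]. For real Gaussian factors, normality is known at sufficiently large depth [HP]. Huang and Hanin [HH] list the case $M\asymp N$ as unknown even for real Gaussian factors. The case $M=1$ is classical [PY].

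### New results

Set
$$\lambda_+=\frac{(M+1)^{M+1}}{M^M},\qquad P=\frac{(2(M+1)N^2)^{1/3}}{M},\qquad \kappa=\mathbb E|\xi|^4-1-\frac2\beta .$$
Let $H_t$ be the $n\times n$ Hermitian Brownian motion (real if $\beta=1$) with $\operatorname{Var}\operatorname{tr}(BH_t)=\frac2\beta t\operatorname{tr}B^2$. Let $Q^{(n)}$ solve the Itô equation
$$dQ=Q^{1/2}\,dH\,Q^{1/2},\qquad Q(0)=I_n.\tag{1}$$

**Theorem.** Fix $k$ and let $N\to\infty$. All limits are in distribution.

**(a)** Let $\xi$ be sub-Gaussian and $1\le M=o(N)$. Then $\big(P\log(\lambda_j/\lambda_+)\big)_{j\le k}$ converges to the top $k$ points of the Airy$_\beta$ point process.

**(b)** Suppose only that $x^3\,\mathbb P(|\xi|>x)\to0$. The limit
$$\Lambda(t)=\lim_{n\to\infty}\operatorname{spec}\big(Q^{(n)}(t)/n\big),\qquad t>0,$$
exists in finite-dimensional distributions, and all its coordinates are almost surely positive. If $M_i/N\to t_i>0$ for $i\le r$, then the vectors $\operatorname{spec}(Y_{M_i}^*Y_{M_i}/N)$ converge jointly in $\ell^2$ to the $\Lambda(t_i)$.

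**(c)** Let $\xi$ be sub-Gaussian, $t=M/N\to\infty$ and $M=o(N^3)$. Then the variables
$$\frac{\log(\lambda_j/N)+(j-1+1/\beta)t}{\sqrt{2t/\beta}},\qquad j\le k,$$
converge to independent standard normals.

**(d)** The range in (c) is sharp. For sub-Gaussian $\xi$ and $M=N^3$, the variable with $j=1$ converges to a normal law of variance one and mean $m_\beta-\kappa(1+2/\beta)\sqrt{\beta/8}$. Here $m_\beta$ depends only on $\beta$.

No symmetry or smoothness of the law of $\xi$ is assumed. We do not treat the bulk, which the question and the conjecture also mention.

For $\beta=2$, taking $\xi$ Gaussian identifies $\log\Lambda$ with Ahn's process. Thus $\log\Lambda_1(t)+t/2$ has law $F_{\rm crit}(\cdot\,;t)$, and it is the scaling limit of the layered last-passage time of Berezin and Strahov [BS]. For $\beta=1$ we also obtain the two limits predicted in [A1].

**Corollary.** As $t\to0$, the points $2^{1/3}t^{-2/3}(\log\Lambda_j(t)-1-\log t)$ converge to Airy$_\beta$. As $t\to\infty$, the conclusion of (c) holds with $\Lambda_j(t)$ in place of $\lambda_j/N$.

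*Proof.* Given a sequence $t_i$, use (b) to choose $N_i$ so large that the rescaled law at depth $\lfloor t_iN_i\rfloor$ is within $1/i$ of that of $\Lambda(t_i)$. Then apply (a) or (c). ∎

### Method

Our method has a parallel in [BS]. There a last-passage time is identified with an extreme singular value of a product having only $n$ columns. Although $n$ is far smaller than the width of the factors, subtracting $\log n$ recovers the full critical process. So the edge is already visible in a *thin* product.

Lemma 1 shows that this principle needs no integrability. It holds for every entry law, with error $O(n^{-1/2})$ uniformly in $N$ and $M$. This reduces (b)–(d) to finite-dimensional martingale problems. Random compression was used for a different extreme singular value problem in [TV]. For Gaussian entries, (1) is the covariance diffusion of [LNR].

Part (a) needs a second tool, high moments [S]. We reduce them to cubic ribbon graphs, as in [O, FS], with estimates uniform in $M$. For another moment approach to non-symmetric entries, for one Wigner matrix, see [B].

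Below, $C$ and $c$ are positive constants independent of $N$ and $M$.

## 2. Thin products

Let $G$ be an $N\times n$ matrix of independent standard Gaussians, real or complex according to $\beta$. Write $D_k(Q)$ for the leading principal $k\times k$ minor of $Q$.

**Lemma 1.** Let $A\succeq0$ be deterministic with eigenvalues $a_1\ge a_2\ge\cdots$, and let $Q=G^*AG$.

1. $\mathbb E\|\operatorname{spec}(Q/n)-\operatorname{spec}A\|_2\le\sqrt{2/n}\,\operatorname{tr}A$.
2. If $n=2k$, the upper right $k\times k$ minor $J$ of $Q$ satisfies $\mathbb E|J|^2\le(k!)^2a_k(\operatorname{tr}A)^{2k-1}$.
3. Put $T_j=\sum_{i\ge j}a_i$. If $a_k>0$ and $k\le n$, then $\log\big(D_k(Q)/(T_1\cdots T_k)\big)$ is tight, uniformly in $A$ and $N$.

*Proof.* The nonzero eigenvalues of $Q/n$ are those of $A^{1/2}GG^*A^{1/2}/n$. The mean squared Frobenius distance from this matrix to $A$ is
$$n^{-1}\big[(\operatorname{tr}A)^2+(2/\beta-1)\operatorname{tr}A^2\big].$$
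The Hoffman–Wielandt inequality gives item 1.

We may now take $A$ diagonal. Write $a_I=\prod_{i\in I}a_i$ for $|I|=k$. The terms in the Cauchy–Binet expansion of $J$ are orthogonal, so $\mathbb E|J|^2=(k!)^2\sum_Ia_I^2$. The largest index in $I$ is at least $k$, which gives item 2.

Likewise $D_k(Q)=\sum_Ia_IZ_I$, where the $Z_I$ are positive and integrable, with a common law depending only on $k$ and $\beta$. Any convex combination $Z$ of them satisfies $\mathbb EZ=\mathbb EZ_I$ and $\mathbb P(Z<\epsilon/2)\le2\mathbb P(Z_I<\epsilon)$. Finally, choosing the indices one at a time gives
$$T_1\cdots T_k/k!\le\sum_Ia_I\le T_1\cdots T_k .$$
This proves item 3. ∎

Take $G$ independent of the $X_m$, and put
$$A_m=Y_m^*Y_m/N,\qquad U_m=Y_mG/\sqrt N,\qquad Q_m=U_m^*U_m=G^*A_mG .$$
Note that $\mathbb E\operatorname{tr}A_m=1$ for all $m$ and $N$.

For a fixed $N\times n$ matrix $U$ with rows $u_j^*$, let $\delta(U)=\sum_j|u_j|^4$. Then $U^*X_m^*X_mU=N^{-1}\sum_{i\le N}y_iy_i^*$, where the $y_i$ are independent copies of $y=\sum_j\bar\xi_ju_j$. For Hermitian $B$ and $S=UBU^*$, direct expansion gives
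$$\mathbb E|y|^4\le3(\operatorname{tr}U^*U)^2+\mathbb E|\xi|^4\,\delta(U),\tag{2}$$
$$\operatorname{Var}(y^*By)=\operatorname{tr}S^2+|\mathbb E\xi^2|^2\operatorname{tr}SS^{\mathsf T}+\big(\mathbb E|\xi|^4-2-|\mathbb E\xi^2|^2\big)\sum_jS_{jj}^2.\tag{3}$$
The last sum is at most $\|B\|^2\delta(U)$.

## 3. Proof of (b)

**Truncation.** Let $\tilde\xi$ be $\xi1_{|\xi|\le N}$, centred and normalised. The tail assumption gives $\mathbb E|\tilde\xi|^4=o(N)$ and $\mathbb E|\xi-\tilde\xi|^2=o(1/N)$. The correlation $\varrho$ of $\xi$ and $\tilde\xi$ is real and equals $1-o(1/N)$. For $m=O(N)$,
$$\mathbb E\|Y_m-\tilde Y_m\|_F^2=2N(1-\varrho^m)=o(N).$$
Hence $\mathbb E\|A_m-\tilde A_m\|_F\to0$, and we may replace $\xi$ by $\tilde\xi$. We drop the tilde. Now $\mathbb E|\xi|^4=o(N)$, the variables $|\xi|^2$ are uniformly integrable, and $|\mathbb E\xi^2|^2\to2/\beta-1$.

**Lemma 2.** For fixed $n$, the process $Q_{\lfloor Nt\rfloor}$ converges to $Q^{(n)}(t)$.

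*Proof.* Equation (1) has smooth elliptic coefficients on the positive definite cone. Its solution stays in a compact part of the cone on bounded time intervals. Indeed, $\operatorname{tr}Q$ is a positive local martingale and $\log\det Q$ is a Brownian motion with constant drift. So (1) is well posed.

The sequence $Q_m$ is a martingale, and $Q_0\to I$ in probability. Fix $R$ and $T$, and let $\zeta$ be the first $m$ with $\operatorname{tr}Q_m>R$ or $m\ge TN$. By (2), the numbers $b_m=\mathbb E[\delta(U_m);\,m<\zeta]$ satisfy
$$b_{m+1}\le 3R^2/N+o(1)\,b_m,\qquad b_0=O(1/N).$$
Thus $b_m\le C/N$. By (3), up to time $\zeta$ the predictable bracket of $\operatorname{tr}BQ_m$ differs from
$$\frac{2}{\beta N}\sum_{i<m}\operatorname{tr}(BQ_i)^2$$
by $o(1)$ in probability, uniformly in $m$. The jumps of the bracket are uniformly $o(1)$.

It remains to control the jumps of $Q_m$. Write $\xi=\xi'+\xi''$, where $\xi'$ is the centred truncation at a fixed level $L$. Split $y=y'+y''$ accordingly. Then $Q_{m+1}-Q_m=Z'_m+Z''_m$, where $Z'_m$ is the conditionally centred average of the $y_i'y_i'^*$.

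On $\{m<\zeta\}$ we have $\mathbb E\|Z'_m\|^4\le C_LN^{-2}$. Applying (2) to $\xi''$ gives $\mathbb E|y''|^4\le3R^2(\mathbb E|\xi''|^2)^2+o(1)$ there. By Cauchy–Schwarz, $\mathbb E\|Z''_m\|^2\le(\epsilon_L+o(1))/N$, with $\epsilon_L\to0$ as $L\to\infty$. It follows that
$$\mathbb E\max_{m<\zeta}\|Q_{m+1}-Q_m\|^2\to0 .$$
These are the hypotheses of the martingale diffusion approximation theorem [EK, Theorem 7.4.1], localised to compact subsets of the cone. ∎

By Lemma 1, the joint laws of $(\operatorname{spec}A_{M_i})_{i\le r}$ and $(\operatorname{spec}(Q_{M_i}/n))_{i\le r}$ are within $r\sqrt{2/n}$ in the bounded Lipschitz metric. For each $n$, the second law converges by Lemma 2. Hence the first law is Cauchy in $N$. Its limit is within $r\sqrt{2/n}$ of the law of $(\operatorname{spec}(Q^{(n)}(t_i)/n))_{i\le r}$. This proves both convergence statements.

For positivity, take $n=2k$ and $M/N\to t$. Item 2 of Lemma 1 gives
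$$\mathbb P(\lambda_k/N\le\epsilon)\le R^{-1}+\mathbb P(|J|\le\eta)+(k!)^2\epsilon R^{2k-1}\eta^{-2}.$$
Here $J$ converges to a minor of $Q^{(2k)}(t)$. That minor is almost surely nonzero, because an elliptic diffusion has a density. Let $N\to\infty$, then $\epsilon\to0$, and finally $\eta\to0$ and $R\to\infty$. This gives $\Lambda_k(t)>0$ almost surely. ∎

## 4. Proof of (c) and (d)

Take $n=k+1$. Write $U_0=O_0R_0$ and $X_mO_{m-1}=O_mR_m$, where $O_m$ has orthonormal columns and $R_m$ is upper triangular. Put $\Delta_m=R_m^*R_m-I$. Then
$$D_j(Q_M)=\prod_{m=0}^MD_j(I+\Delta_m).$$

Given the past, $\Delta_m$ is an average of $N$ centred i.i.d. matrices with uniformly bounded moments. Its conditional $r$-th moment is therefore $O(N^{-r/2})$ for every $r$. In particular, with probability $1-o(1)$ we have $\|\Delta_m\|\le\frac12$ for all $m\le N^3$. When $\|\Delta_m\|\le\frac12$, we have $\delta(O_m)\le4N^{-2}\sum_i|y_i|^4$. Since always $\delta(O_m)\le n$, we get $\mathbb E\delta(O_m)\le C/N$.

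Let $\Delta$ be the leading $j\times j$ block of $\Delta_m$. Put $L_m=\log\det(I+\Delta)$ if $\|\Delta_m\|\le\frac12$, and $L_m=0$ otherwise. Then
$$L_m=\operatorname{tr}\Delta-\tfrac12\operatorname{tr}\Delta^2+\tfrac13\operatorname{tr}\Delta^3+O(\|\Delta_m\|^4).$$
The last two terms have conditional mean $O(N^{-2})$. Summing (3) over an orthonormal basis of Hermitian $j\times j$ matrices gives
$$\mathbb E[L_m\mid\text{past}]=-\frac1N\sum_{i\le j}\Big(i-1+\frac1\beta\Big)+O\Big(\frac{\delta(O_{m-1})}N+\frac1{N^2}\Big).$$
The conditional variance of $L_m-\operatorname{tr}\Delta$ is $O(N^{-2})$. Sum over $m$ and apply item 3 of Lemma 1 to $A_M$. For $j\le n$ we obtain
$$\log T_j=-\Big(j-1+\frac1\beta\Big)t+\sum_{m=1}^M(\Delta_m)_{jj}+O_{\mathbb P}\Big(1+\frac M{N^2}\Big).\tag{4}$$

By (3), the vectors $((\Delta_m)_{jj})_j$ have conditional covariance $N^{-1}\big(\frac2\beta I+O(\delta(O_{m-1}))\big)$. Their fourth moments are $O(N^{-2})$. By the martingale central limit theorem, the sums in (4), divided by $\sqrt{2t/\beta}$, converge to independent standard normals. The error in (4) is $o_{\mathbb P}(\sqrt t)$ when $M=o(N^3)$.

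Finally, (4) shows that $T_{j+1}/T_j\to0$ in probability. So $\lambda_j/N=T_j-T_{j+1}=(1+o_{\mathbb P}(1))T_j$. This proves (c).

For (d), take $j=1$ and expand one order further. Let $v_r$ be the conditional $r$-th moment of $|y|^2-1$, where $y$ is now scalar. Then
$$\mathbb E[L_m\mid\text{past}]=-\frac{v_2}{2N}+\frac{v_3}{3N^2}-\frac{3v_2^2}{4N^2}+O(N^{-5/2}).$$
Let $\delta_m$ be the value of $\delta$ on the first column of $O_m$. By (3), $v_2=2/\beta+\kappa\delta_{m-1}$. By the central limit theorem, $v_3$ tends in $L^1$ to its Gaussian value. By the conditional law of large numbers, $N\delta_m\to1+2/\beta$ in $L^1$. Both limits are uniform in $m$.

The error in (4) is therefore $\big(C_\beta-\frac\kappa2(1+2/\beta)+o_{\mathbb P}(1)\big)M/N^2$, where $C_\beta$ depends only on $\beta$. For $M=N^3$ we have $M/N^2=\sqrt t$, and (d) follows. ∎

## 5. Proof of (a)

Put $\tau=(M+1)/N$ and $\sigma^2=M/(M+1)$. Then
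$$\tau\sigma^3P^{3/2}=\sqrt2,\qquad P\to\infty,\qquad P\le CN^{2/3}.\tag{5}$$

**Proposition 3.** Fix $c_1,\dots,c_\ell>0$ and integers $p_a\sim c_aP$. Let
$$F=\prod_{a=1}^\ell\operatorname{tr}\,(Y_M^*Y_M/\lambda_+)^{p_a}.$$
Then $\mathbb EF$ has a finite limit that depends only on $\beta$ and $c_1,\dots,c_\ell$.

This implies (a) by the usual argument [S]. Let $\nu_N$ be the point process of the $P\log(\lambda_j/\lambda_+)$. By Proposition 3 and convexity, the Laplace transform of $\mathbb E\nu_N^{\otimes\ell}$ converges on $(0,\infty)^\ell$. So the measures $e^{x_1+\dots+x_\ell}\,\mathbb E\nu_N^{\otimes\ell}$ converge weakly, with the same limit as for $M=1$ and Gaussian $\xi$.

In that case the top points converge to Airy$_\beta$ [RRV], and Proposition 3 supplies uniform integrability. Hence, in every case, the joint moments of the counts $\nu_N((x,\infty))$ converge to those of Airy$_\beta$. For $\beta=1,2$ the limiting counts have exponential moments, so their moments determine their law.

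We now prove Proposition 3. Write $p=\sum_ap_a$.

### 5.1 Diagrams

Represent the $a$-th trace by a rooted oriented polygon with $2Mp_a$ sides. Its corners have *heights* $0,1,\dots,M,M-1,\dots,0,1,\dots$. A side between heights $m-1$ and $m$ has *level* $m$. Expanding $F$ gives a sum over labellings of the corners by $\{1,\dots,N\}$. Each side of level $m$ carries an entry of $X_m$, conjugated if the side descends.

A *diagram* $\Gamma$ is a partition of the sides of each level into pairs and triples. Glue each class into one edge, respecting heights. This gives a multigraph of *double* and *triple* edges, whose vertices are the resulting classes of corners.

Let $V$ be the number of vertices and $h$ the number of triple edges. Let $\chi$ be the number of edges minus $V$. Set
$$\psi=Mp-V=\chi+h/2,\qquad w(\Gamma)=\lambda_+^{-p}N^{-\psi}.$$
The weight $w$ is multiplicative over components. Corners pair up the ends of sides, so every vertex meets an even number of triple edges.

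By Wick's formula, the Gaussian expectation $\mathbb E_{\rm G}F$ is the sum of $w(\Gamma)$ over diagrams with $h=0$. For $\beta=2$ we keep only those in which paired sides have opposite directions.

The polygons consist of $2p$ monotone *strands* between heights $0$ and $M$. Level $m$ induces a partition $\pi_m$ of the strands. Let $\pi_0$ and $\pi_{M+1}$ pair the strands that share a corner at heights $0$ and $M$, respectively. The vertices of height $m$ are the blocks of the join $\pi_m\vee\pi_{m+1}$.

Let $d_v\ge1$ be half the size of the block $v$. At most $d_v$ edges of a given level meet $v$, and
$$\sum_{v\text{ of height }m}d_v=p,\qquad\sum_v(d_v-1)=p+\psi.\tag{6}$$

### 5.2 Removing trees

In a connected diagram that is not a tree, delete leaves until none remain. The result is the *core*. Its polygons are closed height walks, and each of their corners is a *peak*, a *valley* or *straight*.

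Let $z$ mark corners of height $0$. Let $q(z)$ count gluings of one polygon into a tree, including the empty polygon. The trees removed from a core corner of height $m$ have generating function
$$q\ \ \text{(straight)},\qquad q^{M+1-m}\ \ \text{(peak)},\qquad zq^{m+1}\ \ \text{(valley)}.\tag{7}$$

Indeed, a straight corner, or a peak at height $M$, is filled by whole periods glued into a tree. A peak at $m<M$ is filled by an upward edge carrying a peak filling at $m+1$, followed by a straight filling. Valleys are symmetric. Splitting off the first edge of a tree in the same way gives $q=1+zq^{M+1}$. Hence $q(1/\lambda_+)=1+1/M$, and Lagrange inversion gives
$$[z^j]q^R=\frac{R}{(M+1)j+R}\binom{(M+1)j+R}{j}.$$

The trees on polygon $a$ have total weight $N\lambda_+^{-p_a}[z^{p_a}]q\le2N$. If $p_a\sim c_aP$, then by (5) and Stirling's formula this weight tends to
$$\frac1{2\sqrt\pi\,c_a^{3/2}}.\tag{8}$$

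Suppose that polygon $a$ of a core has $k_a$ peaks and $2n_a$ straight corners. The product of (7) over its corners is $z^{k_a}q^{(M+1)k_a+n_a}$, and there are $p_a$ choices of root. So the diagrams with this core have total weight
$$\frac{N^{-\psi}}{|\mathrm{Aut}|}\;M^{-\#\{\text{sides}\}/2}\,(M+1)^{\#\{\text{straight corners}\}/2}\prod_a\Phi_a .\tag{9}$$
Here $\mathrm{Aut}$ is the group of rotations of the polygons that preserve the core, and
$$\rho_a=k_a+\frac{n_a}{M+1},\qquad \Phi_a=\frac{p_a\rho_a}{p_a+n_a/(M+1)}\;\mathbb P\Big(\mathrm{Bin}\big((M+1)p_a+n_a,\tfrac1{M+1}\big)=p_a-k_a\Big).$$

We may assume $k_a\le p_a$, and always $n_a\le(M-1)k_a$. So the binomial mean lies in $[p_a,2p_a]$, and it exceeds $p_a-k_a$ by $\rho_a$. The standard binomial bound and local limit theorem give, uniformly in $M$,
$$\Phi_a\le C\frac{\rho_a}{\sqrt{p_a}}e^{-c\rho_a^2/p_a},\qquad \Phi_a\to f_{c_a}(y):=\frac{y\,e^{-y^2/2c_a}}{\sqrt{2\pi c_a}}\quad\text{if }\frac{\rho_a}{\sigma\sqrt P}\to y.\tag{10}$$

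### 5.3 Long edges

Suppress every core vertex of degree two that lies between two double edges, and forget heights. The result is the *kernel*, again a gluing of polygons. It has triple edges and *long edges*, which stand for paths of double edges. Cores that are a single cycle of double edges are treated separately.

The heights along a long edge split into monotone *runs*. Describe each end by a state $(i,\uparrow)$ with $i<M$, or $(j,\downarrow)$ with $j>0$. The state records the height and the direction in which the path leaves that end. By (9), a run has weight
$$W\big((i,\uparrow),(j,\downarrow)\big)=M^{-1}(1+1/M)^{j-i-1}1_{j>i}.$$
Extend $W$ to a symmetric matrix that vanishes between states of equal direction. Paths with $r$ runs and end states $x,x'$ then have total weight $W^r(x,x')$.

Define the *size* of a path as the sum over its runs of $(M+\text{length})/(2M+2)$. It lies in $[r/2,r]$. Note that $\rho_a$ is exactly the size of the closed walk along polygon $a$. Put
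$$\phi(i,\uparrow)=M-i,\qquad\phi(j,\downarrow)=j,\qquad Z=\sum_{j\le M}j^2,\qquad\mu=\frac{M^2(M+1)}{4Z}.$$

**Lemma 4.** The following hold uniformly in $M,x,x'$.

1. $W^r(x,x')\le C/M$ for $r\ge1$.
2. $|W^r(x,x')-\phi(x)\phi(x')/Z|\le Ce^{-cr}/M$ when the parity of $r$ matches the two directions.
3. For fixed $\epsilon>0$, paths whose size differs from $\mu r$ by more than $\epsilon r$ contribute $o(1)/M$ to $W^r(x,x')$ as $r\to\infty$.

*Proof.* Downward induction on $i$ gives $\sum_{j=i+1}^MM^{-1}(1+1/M)^{j-i-1}j=M-i$. Together with reflection, this shows $W\phi=\phi$. Hence $\|W\|=1$, and $W(x,x')\phi(x')/\phi(x)$ is a reversible Markov kernel with stationary law $\phi^2/2Z$.

From any state $(i,\uparrow)$, this chain moves to a height above $M/2$ with probability at least $\frac12$. From there it reaches each height $i'\le M/2$ with probability at least $1/(2M)$. So the two-step chain satisfies Doeblin's condition uniformly in $M$. Apart from the simple eigenvalues $\pm1$, the spectrum of $W$ therefore lies in $[-e^{-c},e^{-c}]$. The entries of $W$ are at most $e/M$, so its rows have norm at most $e/\sqrt M$. Items 1 and 2 follow.

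The stationary mean size of a run is $\sum_jj^3/((M+1)Z)=\mu$. By Chebyshev's inequality, a deviation of order $\epsilon r$ has stationary probability $O(1/(\epsilon^2r))$. Remove the first and last runs, each of weight at most $e/M$. Paths with $\phi\le\eta M$ at one of the new ends contribute at most $C\eta/M$, by item 1. The other deviating paths contribute at most $C/(\eta^2\epsilon^2rM)$. This gives item 3. ∎

### 5.4 A uniform bound

**Lemma 5.** Fix $B,\theta\ge1$. For large $N$, uniformly over $p_1,\dots,p_\ell\ge1$ with $p\le BP$, the sum of $\theta^\psi w(\Gamma)$ over connected diagrams that are not trees is bounded. The terms with $h>0$ sum to $o(1)$.

*Proof.* **Step 1: $\psi\ge32BP$.** Fix a partition $\pi$ of the strands into pairs and triples. At most $(2ep/n)^{n/2}$ unions of its blocks have size $n$. An $n$-set has at most $(Cn)^{2n/3}$ partitions into pairs and triples. Take $x=c/(MP^{4/3})$ with $c$ small. Summing over the blocks of $\pi\vee\pi'$ of size at least four gives
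$$\sum_{\pi'}\prod_{b\in\pi\vee\pi'}x^{|b|/2-1}\le\exp\Big(x^{-1}\sum_{n=4}^{2p}(Cpn^{1/3}x)^{n/2}\Big)\le e^{Cp^2x}\le e^{CP/M}.$$
Iterate over the levels. By (6), at most $e^{CP}x^{-p-\psi}$ diagrams have a given $\psi$. Since $\lambda_+\ge M$, their total weight is at most
$$e^{CP}(CP^{4/3})^p(C\tau P^{4/3})^\psi\le(CP^{-1/8})^\psi .$$
These terms sum to $o(1)$, even with the factor $\theta^\psi$. From now on we may assume $\chi+1\le CP$.

**Step 2: cycles of double edges.** Such a core has one or two polygons. If it has $r$ runs, mark one of its $r/2$ valley vertices. By Lemma 4 and (10), the total weight is at most
$$C\sum_r\frac1r\cdot\frac{r}{\sqrt{p_1}}e^{-cr^2/p_1}\le C.$$

**Step 3: counting kernels.** Let $j_v$ be the number of triple edges at $v$, and put $\omega=\sum_{j_v>0}(j_v/2-1)$. Then $0\le\omega\le h$. Suppose the kernel has $g$ long edges and $V_0$ vertices with $j_v=0$. Then $\chi=\omega+g-V_0$ and $3V_0\le2g$. Hence
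$$g\le3(\chi-\omega),\qquad\omega\le\chi .$$

We claim that the number of kernels with given $\chi,h,\omega$ is at most
$$C^{\chi+h+1}(\chi+1)^{\chi+\omega}.\tag{11}$$
At a vertex $v$, the corners join the half-edges into a connected graph with $\deg v$ nodes and $\deg v+j_v/2$ links. Order the half-edges by a depth-first search of this graph. Its spanning tree, together with the side ends it uses, then has at most $C^{\deg v}$ possibilities. The remaining side ends can be paired in $(j_v+1)!!$ ways. Since $j_v\le2\omega+2$, the product over all vertices is at most $C^{g+h}(\chi+1)^\omega$.

It remains to count connected multigraphs with ordered half-edges. Cutting the $\chi+1$ edges outside a spanning tree gives a plane tree, and the cut ends can be paired in $(2\chi+1)!!$ ways. So there are at most $C^{g+h}(2\chi+1)!!$ such multigraphs, edge types included. Labelling and orienting the polygons costs a constant. This proves (11).

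**Step 4: summing over heights.** Fix a kernel and the numbers of runs $r_1,\dots,r_g$. We claim that the powers of $M$ and $M+1$ in (9), summed over all heights, total at most $C^{\chi+h+1}M^\chi$.

A long edge gives $C/M$ by Lemma 4, and a triple edge gives $M^{-3/2}$. Sharing these factors between the two ends gives $M^{-1/2}$ for each kernel corner. Up to constants, a straight corner therefore contributes $1$, and a peak or valley contributes $M^{-1/2}$.

Call a component of the kernel with its long edges deleted a *cluster*. Once the directions of all half-edges are chosen, a cluster has one free height. If it has $u$ peaks and valleys, it contributes $M^{1-u/2}$. Its share of $\chi$ is
$$\chi'=\#\{\text{triple edges}\}-\#\{\text{vertices}\}+\tfrac12\#\{\text{long half-edges}\}.$$
We need $1-u/2\le\chi'$. This is clear if $\chi'\ge1$. Only two other cases occur.

- The cluster is a single cubic vertex. Then $\chi'=\frac12$. Two of its half-edges have the same direction, so $u\ge1$.
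- The cluster is a cycle of triple edges with at most one long half-edge. Then $\chi'\ge0$. Its highest or its lowest vertex has no long edge, so $u\ge3$.

This proves the claim.

**Step 5: summing over runs.** Put $R=\sum_i(r_i-1)$. Then $R\le\sum_a\rho_a$, so (10) gives
$$\prod_a\Phi_a\le Ce^{-cR^2/P}\le C^{\chi+1}e^{-R\sqrt{(\chi+1)/P}} .$$
One kernel therefore has weight at most
$$C^{\chi+h+1}\tau^\chi N^{-h/2}\big(P/(\chi+1)\big)^{g/2}.\tag{12}$$
Multiply by (11), and use $g\le3(\chi-\omega)$, $\tau\le CP^{-3/2}$ and $\chi+1\le CP$. The result is at most
$$C^{\chi+h+1}(\chi+1)^{\omega-\chi/2}N^{-h/2}\le C^{\chi+h+1}(\chi+1)^{-\chi/8}N^{-h/12}.$$
The last step uses $\omega\le\frac38\chi+\frac58h$ and $\chi+1\le CN^{2/3}$. Multiplying by $\theta^\psi$ and summing proves the lemma. ∎

### 5.5 The Gaussian limit

By Lemma 5 and multiplicativity, it suffices to find the limit for connected diagrams with $h=0$ and fixed $\chi$. Trees are covered by (8).

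Let $\chi\ge1$. By (12), only kernels with $g=3\chi$ survive. These are cubic and have $2\chi$ vertices. Rescale the size of each long edge by $\sigma\sqrt P$. By Lemma 4 and (10), the sums over runs are Riemann sums with a Gaussian majorant.

The number of runs has a prescribed parity. So a long edge with end states $x,x'$ and rescaled size $s$ gives
$$\phi(x)\phi(x')\frac{\sigma\sqrt P}{2\mu Z}\,ds=\phi(x)\phi(x')\frac{2\sigma\sqrt P}{M^2(M+1)}\,ds .$$
A cubic vertex with mixed directions has two straight corners. Summing the factors $\phi$ and the corner weights over heights and directions, each vertex gives
$$\sum_{m=0}^M\big[m^3+(M-m)^3+3M(M+1)m(M-m)\big]=\tfrac12M^3(M+1)^2 .$$

Each unit of $\chi$ accounts for three edges, two vertices and a factor $1/N$. Their product is $2\tau\sigma^3P^{3/2}=2\sqrt2$, so all dependence on $M$ cancels. A cubic kernel $\mathcal K$ contributes, in the limit,
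$$\frac{(2\sqrt2)^\chi}{|\mathrm{Aut}\,\mathcal K|}\int_{(0,\infty)^{3\chi}}\prod_af_{c_a}\big(y_a(s)\big)\,ds,$$
where $y_a(s)$ is the perimeter of polygon $a$.

For $\chi=0$, mark a valley as in Step 2. By Lemma 4, the sum of $W^r(x,x)$ over upward states tends to $1$ for even $r$. The limit is a fixed combinatorial multiple of $\int_0^\infty\prod_af_{c_a}(y_a(s))\,ds/s$.

The restriction imposed for $\beta=2$ depends only on the kernel, or on the type of the cycle. This proves Proposition 3 for Gaussian entries. It also shows that diagrams with $h=0$ and two parallel edges have total weight $o(1)$, since they require a long edge or cycle with at most two runs.

### 5.6 Large degrees

Let $d_*=\max_vd_v$ and $s=\psi+\ell$. Every diagram has cycle rank at most $s$, and $h\le2s$.

**Lemma 6.** For fixed $\theta\ge1$ and all $r$,
$$\sum_{\Gamma:\ d_*\ge r}\theta^sw(\Gamma)\le N^C(2/3)^r.$$

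*Proof.* Let $d_v\ge r$. At most $2s+1$ edges at $v$ lie in a core or lead towards one. Each other edge carries a pendant tree.

A *bud* is a pair of consecutive pendant trees at $v$, one pointing up and one down. At heights $0$ and $M$, a bud is a single pendant tree. Removing a bud deletes whole periods from one polygon, lowers $d_v$ by one, and preserves $\psi$. By (7), the buds that can be inserted at a given corner have generating function $zq^M$. At $z=1/\lambda_+$ this equals $1/(M+1)\le\frac12$.

Remove as many buds as possible without deleting every edge at $v$. At most $n=6s+3$ corners remain at $v$, so at least $r-n$ buds were removed. All ways of reinserting them have total weight at most
$$\sum_{j\ge r-n}\binom{j+n-1}{j}2^{-j}\le(2/3)^{r-n}4^n .$$
There are at most $N^C$ choices of $v$, of the roots and of the reduced polygon sizes. Sum over the reduced diagrams, using Lemma 5 with a larger $\theta$ and the bound $2N$ for trees. ∎

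### 5.7 General entries

Since $\xi$ is sub-Gaussian, there is $K\ge1$ such that both $\xi$ and the Gaussian satisfy
$$\mathbb E|\xi|^m\le K^{\lfloor(m-1)/2\rfloor}\,(2\lfloor m/2\rfloor-1)!!\qquad(m\ge2).$$
The double factorial is at most the number of partitions of an $m$-set into pairs and at most one triple.

In the expansion of $F$, a term in which some entry occurs once has mean zero. A term in which every entry occurs exactly twice has the same mean as in the Gaussian case.

Give the vertices of $\Gamma$ independent uniform labels, and write $\mathbf E$ and $\mathbf P$ for this randomness. Each edge then names a matrix entry. Let $D$ be the number of edges minus the number of distinct entries named. The moment bound gives
$$|\mathbb EF-\mathbb E_{\rm G}F|\le2\sum_\Gamma w(\Gamma)\,\mathbf E\big[K^{D+h}1_{D+h>0}\big].$$
By Cauchy–Schwarz, it suffices to prove, with $\theta=K^2$, that
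$$\sum_\Gamma w(\Gamma)\,\mathbf P(D+h>0)\to0,\qquad\sum_\Gamma w(\Gamma)\,\mathbf E\,\theta^{D+h}\le C.\tag{13}$$

**The first estimate.** By Lemmas 5 and 6 and Section 5.5, we may assume that $h=0$, $\psi\le\log N$, $d_*\le\log^2N$, and that $\Gamma$ has no parallel edges. Two edges of the same level name the same entry with probability $1/N$ if they share a vertex, and $1/N^2$ otherwise. By (5) and (6),
$$\mathbf P(D>0)\le\frac{d_*(p+\psi)}N+\frac{Mp^2}{N^2}\to0 .$$

**The second estimate.** Choose a rooted spanning forest and reveal the labels one at a time, parents first. Let $D'$ count the forest edges that repeat the entry of an earlier forest edge. Then $D+h\le D'+3s$.

For a non-root vertex $v$, consider the earlier forest edges at the level of its parent edge. Let $a_v$ count those having an endpoint with the height and label of the parent of $v$. The parent edge repeats an entry with conditional probability at most $a_v/N$. Hence $\mathbf E\big[\theta^{2D'}e^{-\theta^2\sum a_v/N}\big]\le1$, and by Cauchy–Schwarz
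$$\mathbf E\,\theta^{D'}\le\Big(\mathbf E\,e^{\theta^2\sum_va_v/N}\Big)^{1/2}.\tag{14}$$

Always $\sum a_v\le Mp^2$, so (14) is at most $e^{C\sqrt P}$. By Lemma 6, the diagrams with $d_*>LN/P$ contribute at most
$$N^C\exp\big(C\sqrt P-cLN/P\big).$$
This is $o(1)$ for a large fixed $L$, because $N/P\ge c\max(\sqrt P,N^{1/3})$.

Now let $d_*\le LN/P$. Let $b_v$ be the sum of $d_{v'}$ over earlier vertices $v'$ with the same height and label as $v$. Counting pairs of edges gives
$$\sum_va_v\le\sum_vd_v(d_v-1)+2\sum_vd_vb_v .$$
By (6), the first sum is at most $d_*(p+\psi)\le(C+s)N$.

For the second sum, $b_v\le p$, and its conditional mean is at most $p/N$. Since $d_vb_v/N$ is bounded, the conditional mean of $e^{2\theta^2d_vb_v/N}$ is at most $1+Cd_vp/N^2$. The product of these bounds is at most $\exp(C(M+1)p^2/N^2)=1+o(1)$.

So (14) is at most $C^{s+1}$. Lemma 5 and (8) now give the second estimate in (13). This proves Proposition 3 and completes the proof of the Theorem. ∎
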